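\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\Lambda}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GS}{G_{\QQ,\Sigma}}
\newcommand{\wC}{\widetilde{C}}
\newcommand{\wH}{\widetilde{H}}
\newcommand{\ran}{r_{\mathrm{an}}(E)}
\newcommand{\San}{\#\Sha_{\mathrm{an}}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Eul}{Eul}
\DeclareMathOperator{\Disc}{Disc}
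\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Col}{Col}

\numberwithin{equation}{section}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Exceptional zeros and the conjecture of Mazur--Tate]{On tame heights, exceptional zeros and the refined conjecture of Mazur--Tate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\QQ$ be an elliptic curve of analytic rank at most one. We prove the leading term formula that Mazur and Tate conjectured for the modular elements of $E$, with the analytic order of the Tate--Shafarevich group in place of its order. The formula is exact and integral, it allows any number of exceptional zeros, and it holds at every prime not dividing $\#E(\QQ)_{\mathrm{tor}}$, including $2$ and $3$. Nothing is assumed about Galois images or the non-degeneracy of heights. In the limit along the cyclotomic tower it gives the formula of Mazur, Tate and Teitelbaum for the second derivative of the $p$-adic $L$-function. We also show that the order of vanishing they predict is attained once a suitable auxiliary prime is allowed to ramify.
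\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/\QQ$ be an elliptic curve and let $\ran$ be the order of $L(E,s)$ at $s=1$. At a prime $p$ of split multiplicative reduction the $p$-adic $L$-function has an exceptional zero. Mazur, Tate and Teitelbaum \cite{MTT} predict the equality
\begin{equation}\label{eq:mtt}
\ord_{s=1}L_p(E,s)=1+\ran,
\end{equation}
together with the value of the leading coefficient. In rank zero this follows from \cite{GS} and \cite{BDGP}. In rank one, B\"uy\"ukboduk \cite[Theorem B]{Bu} expressed $L_p''(E,1)$ through Nekov\'a\v{r}'s height of a normalized Beilinson--Kato element, assuming that $p>3$, that $E(\QQ)[p]=0$ and that the height is non-degenerate. Venerucci \cite[Theorem D]{Ve} obtained the height of a Heegner point up to a non-zero rational factor, for $p>3$ and $E[p]$ irreducible. Disegni \cite[Theorem A]{Di} determined that factor when $p\geq5$ and $E$ has a second multiplicative prime.

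The formula for $L_p''(E,1)$ is a limiting case of a much finer prediction. Mazur and Tate \cite[Conjecture 4]{MT87} replace the cyclotomic tower by a finite layer $\QQ(\mu_M)^+$ and $L_p(E,s)$ by a modular element $\theta_M$. Every split multiplicative prime dividing $M$ now contributes an exceptional zero. The conjecture prescribes the power of the augmentation ideal containing $\theta_M$, and the class of $\theta_M$ modulo the next power. This class lies in a finite group, so even an unspecified rational factor can destroy all the information.

The order of vanishing has been studied by Ota \cite{Ota}, Bergunde--Gehrmann \cite{BG} and Bullach--Honnor \cite{BH}. For the leading term in rank zero there is the work of de Shalit \cite{dS} in prime conductor, and \cite{BH} proves its $p$-part for primes $p>3$ with large Galois image. In positive rank the closest result is due to Burns, Kurihara and Sano \cite{BKS}. They treat layers without exceptional zeros and primes $p\nmid 6M$ of good reduction with surjective residual representation, under further local hypotheses. Their formula is conditional, except that for semistable curves of analytic rank one and supersingular $p$ it is proved up to a unit.

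The goal of this article is to prove the whole formula of Mazur and Tate when $\ran\leq1$, with the analytic order of $\Sha$ as the constant.

\subsection{Notation and hypotheses}\label{ss:notation}
Let $N$ be the conductor of $E$, let $f=\sum a_nq^n$ be its newform and let $\omega$ be a N\'eron differential. Put $\Omega=\int_{E(\RR)}|\omega|$ and $w_E=\#E(\QQ)_{\mathrm{tor}}$. For a prime $v$ we write $c_v$ for the Tamagawa number and $E_0\supset E_1\supset E_2$ for the usual filtration. With $\mathbf 1_N$ the trivial character modulo $N$, set
\[
\Eul_v(X)=1-\frac{a_v}{v}X+\frac{\mathbf 1_N(v)}{v}X^2,\qquad n_v=v\Eul_v(1)=[E_0(\QQ_v):E_1(\QQ_v)].
\]
Let $r_0$ be the rank of $E(\QQ)$ and let $\hat h$ be the N\'eron--Tate height, normalized as in the conjecture of Birch and Swinnerton-Dyer. If $\ran\le1$, then $r_0=\ran$, the group $\Sha=\Sha(E/\QQ)$ is finite, and
\[
\San:=\frac{L^{(r_0)}(E,1)\,w_E^2}{\Omega\cdot\mathrm{Reg}(E)\cdot\prod_vc_v}
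\]
is a non-zero rational number \cite{GZ,Ko}.

For $x\in\QQ$ put $\varpi(x)=2\pi\int_0^\infty f(x+iy)\,dy$ and $[x]=\mathrm{Re}\,\varpi(x)/\Omega$. The numbers $[x]$ are rational with bounded denominators. Let $G_M=(\ZZ/M)^\times/\{\pm1\}$ and let $\sigma_a\in G_M$ be the class of $a$. The modular element is
\[
\theta_M=\sum_{a\in(\ZZ/M)^\times}[a/M]\,\sigma_a\in\QQ[G_M].
\]
The letter $I$ always denotes an augmentation ideal.

A \emph{layer} is an integer $M=M_SM_0$, where the prime divisors of $M_S$ form a set $S$ of split multiplicative primes and $M_0$ is squarefree and prime to $M_S$. The extended Mordell--Weil group $E^\dagger$ consists of the points $P\in E(\QQ)$ together with a lift $u_v(P)\in\QQ_v^\times$ under the Tate uniformization for each $v\in S$. It contains the Tate periods $q_v$ and has rank
\[
r=r_0+\#S.
\]
For $t\mid M_0$, let $E^\dagger_t$ be the subgroup of points lying in $E_0(\QQ_v)$ for all $v\notin S$ and in $E_1(\QQ_v)$ for all $v\mid t$. We recall the Mazur--Tate pairing $\langle\,,\rangle:E^\dagger\times E^\dagger_t\to G_{M_St}$, and fix its sign, in \S\ref{ss:heights}. Choose bases $P_i$ of $E^\dagger$ and $Q_j$ of $E^\dagger_t$ modulo torsion, with the same orientation, and put
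\begin{equation}\label{eq:R}
\cR_{S,t}=J\cdot\det\bigl(\langle P_i,Q_j\rangle-1\bigr)\in I^r/I^{r+1},\qquad
J=\frac{\prod_{v\notin S}c_v\prod_{v\mid t}n_v}{[E^\dagger:\sum\ZZ P_i]\,[E^\dagger:\sum\ZZ Q_j]}.
\end{equation}
Up to a unit of $\ZZ[1/w_E]$, the number $J$ is the order of the cokernel of
\begin{equation}\label{eq:coker}
E(\QQ)\lra\prod_{v\mid t}E(\QQ_v)/E_1(\QQ_v)\times\prod_{v\notin S,\ v\nmid t}E(\QQ_v)/E_0(\QQ_v).
\end{equation}
The \emph{corrected discriminant} of Mazur and Tate is
\[
\Disc_M=\sum_{t\mid M_0}\mu(t)\,\varphi(M_0/t)\,\cR_{S,t},
\]
where $\mu$ and $\varphi$ are the functions of M\"obius and Euler and each $\cR_{S,t}$ is lifted to $G_M$. The lifts do not matter. Indeed, for $v\mid M_0$ the element $\nu_v=\sum_{a\equiv1\ (M/v)}\sigma_a$ acts on $I^r/I^{r+1}$ as $v-1$, and multiplication by $\nu_v$ factors through $G_{M/v}$.

\subsection{Statements of the results}

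\begin{thma}
Suppose $\ran\le1$. Then $\San\in\ZZ[1/w_E]$. Let $M$ be any layer and let $A\subset\QQ$ be any subring containing $1/w_E$ and the coefficients of $\theta_M$. Then, in $A[G_M]$,
\[
\theta_M\in I^r\qquad\text{and}\qquad\theta_M\equiv\San\cdot\Disc_M\pmod{I^{r+1}}.
\]
No other rational number can replace $\San$ at all layers.
\end{thma}

In analytic rank at most one, the conjecture of Mazur and Tate is therefore equivalent to the classical formula $\San=\#\Sha$. A proof of the latter for all such curves has been announced in \cite{OA2}; we make no use of it. The integer $w_E$ has to be inverted for $\Disc_M$ to be defined, and the computations of \cite{Ll} indicate that otherwise even the containment $\theta_M\in I^r$ can fail. For a small example, take the curve $y^2+y=x^3-x$, the point $P=(0,0)$ and $M=7$. Then $\theta_7=1-\sigma_3$, $n_7=9$ and $\langle P,9P\rangle=\sigma_3$.

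Now take $S=\{p\}$ and $M=p^n$. In the limit, $\log_p\langle\,,\rangle$ extends to a bilinear form $\tilde h$ on $E^\dagger$. Up to sign and normalization it is the pairing of Nekov\'a\v{r} used in \cite{Bu}. Since $\log_pq_p\neq0$ by \cite{BDGP}, we may form Schneider's height
\[
h_p(P)=\tilde h(P,P)-\frac{(\log_pu_p(P))^2}{\log_pq_p},
\]
which depends only on the point of $E(\QQ)$ underlying $P$.

\begin{thmb}
Suppose $\ran=1$ and let $p$ be a prime of split multiplicative reduction. If $p=2$, assume that $E(\QQ)[2]=0$. Then for every $P\in E(\QQ)$ of infinite order,
\[
\frac12\,\frac{d^2}{ds^2}L_p(E,s)\Big|_{s=1}=\frac{\log_pq_p}{\ord_pq_p}\cdot\frac{L'(E,1)}{\Omega\,\hat h(P)}\cdot h_p(P).
\]
\end{thmb}

\begin{corc}
Suppose that $\ran\le1$, that $p$ is split multiplicative and that $E(\QQ)[p]=0$. For a prime $\ell$, view $\varprojlim_n\theta_{p^n\ell}$ in the Iwasawa algebra of the largest pro-$p$ quotient of $\varprojlim_nG_{p^n\ell}$. For a set of primes $\ell$ of positive density, this element lies in $I^{1+\ran}$ and not in $I^{2+\ran}$.
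\end{corc}

\begin{rem}
We do not prove \eqref{eq:mtt} itself in rank one. By Theorem B it is equivalent to $h_p(P)\ne0$, which remains open. Corollary C is its unconditional counterpart with one tame prime added.
\end{rem}

The proof has three steps. First, a variant of $\theta_M$ is divisible by the determinant of a Selmer complex. This gives the desired congruence with an unknown constant, which might depend on $M$. Second, we adjoin to $M$ a prime $\ell\equiv1\pmod{p^n}$ for which the height with values in $G_\ell$ is non-degenerate. The constant can then be read off from $\theta_\ell$ alone, so it does not depend on $M$. In particular, the exceptional zeros require no computation of derivatives of Coleman maps. Third, the constant for $\theta_\ell$ is found from a tame Gross--Zagier formula.

Several ideas come from earlier work. The use of Selmer complexes and Beilinson--Kato elements follows \cite{Ne,Kob,Bu,BKS,BH}. Descriptions of the Mazur--Tate pairing in Galois cohomology, under restrictive hypotheses, are in \cite{BD,BMC}. The idea of deforming along tame characters whose Frobenius elements converge to an element without fixed vectors, chosen so as to make a pairing non-degenerate, is from \cite{OA1}; see the exposition \cite{BT2}, and \cite{BT1} for related work at $p=2$. We combine it with patching in the manner of Taylor and Wiles. Euler systems without large image hypotheses are also the subject of the recent preprints \cite{X1,X2}; we prove the statement we need, at all primes, in Section~\ref{s:BK}. The tame Gross--Zagier formula is modelled on Perrin-Riou's $p$-adic formula \cite{PR}, with the Rankin--Selberg kernel replaced by an intersection number in the spirit of Jacquet's relative trace formula \cite{Ja}.

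Section~\ref{s:selmer} introduces the Selmer complexes and relates their determinants to heights. Section~\ref{s:BK} proves the divisibility. Section~\ref{s:formulas} constructs the auxiliary primes and deduces the results above. The tame Gross--Zagier formula is proved in Appendix~\ref{s:GZ}.

\section{Selmer complexes and heights}\label{s:selmer}

From now on $p$ is a prime with $E(\QQ)[p]=0$; we allow $p=2$. Put $T=T_pE$ and $W=E[p]$. In this section we fix a layer $M=M_St$ with $p\nmid t$. Let $G$ be the largest $p$-quotient of $G_M$, let $F$ be the corresponding totally real field and let $R=\ZZ_p[G]$. For a Galois module $X$ put $X_R=X\otimes R$, where Galois acts on $R$ by the inverse of the tautological character. Let $\Sigma$ be the set of places dividing $pMN\infty$. Characters of $G$ are regarded as primitive Dirichlet characters.

\subsection{Selmer complexes}\label{ss:complexes}
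Local conditions $U_v\to C^\bullet(\QQ_v,T_R)$ for $v\in\Sigma$ define a Selmer complex \cite[\S6.1]{Ne}. It is an extension of $\bigoplus_vU_v$ by the compactly supported complex $\mathbf R\Gamma_c(\GS,T_R)$, which we form with ordinary cochains at $\infty$.

\begin{define}\label{def:selmer}
Let $\wC$ be the Selmer complex with the following local conditions.
\begin{itemize}
\item[(i)] If $v\in S$, then $U_v=C^\bullet(\QQ_v,\ZZ_p(1)_R)$, mapped by the Tate uniformization.
\item[(ii)] If $v\mid t$, then $U_v=0$.
\item[(iii)] Otherwise $U_v$ consists of all $0$-cochains and of the $1$-cocycles whose class lies in the $p$-adic completion of $E_0(F\otimes\QQ_v)$. At $v=\infty$ we read $E_0=E$.
\end{itemize}
Let $C$ be the Selmer complex with the same $U_\infty$ and with $U_v=0$ for all finite $v\in\Sigma$.
\end{define}

\begin{lemma}\label{lem:amplitude}
The complexes $\wC$ and $C$ are represented by complexes $[R^n\to R^n]$ and $[R^d\to R^{d+1}]$ in degrees $1$ and $2$. Their formation commutes with replacing $F$ by a subfield.
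\end{lemma}

\begin{proof}
The complex $\mathbf R\Gamma_c$ and the complexes in (i) are perfect and commute with base change \cite[Proposition 1.6.5]{FK}. The same holds in (iii). Indeed $\infty$ splits in $F$, and a finite $v$ of this type is unramified in $F$, so that $E_0(F\otimes\QQ_v)$ is cohomologically trivial by Lang's theorem. The Euler characteristic is $1$ for $U_\infty$, it is $-1$ for $U_p$, and it is $0$ for the other $U_v$ and for $\mathbf R\Gamma_c$.

It remains to bound the cohomology after applying $\otimes^{\mathbf L}_R\FF_p$. Each $H^0(U_v\otimes^{\mathbf L}\FF_p)$ injects into $H^0(\QQ_v,W)$, so the $H^0$ of either complex injects into $H^0(\QQ,W)=0$. Its $H^3$ is a quotient of $H^3_c(\GS,W)$, which is dual to $H^0(\QQ,W)=0$. There is no cohomology in higher degrees.
\end{proof}

For a finite $v\neq p$ of type (iii), the complex $U_v$ is represented by $\Fr_v-1$ acting on the inertia invariants of $T_R$, in degrees $0$ and $1$. Adding a prime $\ell$ to $\Sigma$ with condition (iii) does not change a Selmer complex. Hence adding it with the condition $U_\ell=0$ replaces a representing matrix $\phi$ by
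\begin{equation}\label{eq:block}
\begin{pmatrix}\Fr_\ell-1&*\\0&\phi\end{pmatrix},\qquad\text{where}\quad\det(\Fr_\ell-1\mid T_R)=\ell\,\sigma_\ell^{-2}\Eul_\ell(\sigma_\ell).
\end{equation}
By Hasse's bound this determinant is not a zero divisor. Our coefficient rings are local. By the uniqueness of minimal complexes, a matrix representing the base change of a two-term complex to a quotient ring therefore lifts to a matrix representing the complex itself.

Let $X$ be a perfect complex of Euler characteristic zero, and fix a basis of its determinant. For each character $\chi$ such that $X\otimes_\chi\overline\QQ_p$ is acyclic we obtain a non-zero number $\det_\chi X$. We normalize it to be $\chi(\det\phi)$ for a square matrix $\phi$ in degrees $1$ and $2$. We write $\doteq$ for equality up to $\chi(u)$, with $u\in R^\times$ independent of $\chi$. In this sense $\det_\chi$ is well defined and multiplicative in exact triangles.

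\begin{lemma}\label{lem:local}
\begin{itemize}
\item[(a)] For finite $v\ne p$ of type \textup{(iii)} we have $\det_\chi U_v\doteq\Eul_v(\chi(v))^{-1}$.
\item[(b)] Let $v\in S$ with $v\ne p$. If $\chi(v)=1$, then $H^2(U_v)\otimes_\chi\overline\QQ_p\ne0$. Otherwise $U_v$ is acyclic at $\chi$ and $\det_\chi U_v\doteq(1-\chi(v))\Eul_v(\chi(v))^{-1}$.
\item[(c)] If $p\notin S$, the module $(E_0/E_2)(F\otimes\QQ_p)\otimes\ZZ_p$, placed in degree $1$, has $\det_\chi\doteq p^{-2}\Eul_p(\chi(p))^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the description of $U_v$ above.

For (b), let $s$ generate tame inertia and let $\Phi$ be a geometric Frobenius. Then $U_v$ is the shifted cone of the endomorphism $\bigl(\Phi-1,\ \Phi(1+s+\dots+s^{v-1})-1\bigr)$ of the complex $[s-1:\ZZ_p(1)_R\to\ZZ_p(1)_R]$. If $\chi(s)\ne1$, the two components agree at $\chi$, because $\chi(s)^{v-1}=1$, and the determinant is $1$. If $\chi(s)=1$, the components are $\chi(v)/v-1$ and $\chi(v)-1$, and the determinant is their ratio.

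In (c), the piece $E_1/E_2$ is $R/p$. The piece $E_0/E_1$ is $R/(\sigma_p-\alpha)$ for good ordinary reduction with unit root $\alpha$, it is $R/p$ for additive reduction, and it is $0$ otherwise. In every case it is $R/(p\Eul_p(\sigma_p))$.
\end{proof}

\subsection{Height pairings}\label{ss:heights}
We recall the construction of \cite{MT83,MT87}. Let $P\in E^\dagger$ and represent the underlying point by a divisor $\mathbf a$ of degree zero. Let $\cG_P$ be the associated extension of $E$ by $\Gm$. Its points are pairs $(\mathbf b,x)$, with $\mathbf b$ a divisor of degree zero disjoint from $\mathbf a$, subject to $(\dv g,1)=(0,g(\mathbf a))$. It extends uniquely to an extension by $\Gm$ of the identity component of the N\'eron model. A point $(\mathbf b,x)$ above $E_0(\QQ_v)$ is integral if and only if $\ord_vx=-i_v(\mathbf a,\mathbf b)$. Here $i_v$ is N\'eron's symbol, normalized by $i_v(\mathbf a,\dv g)=\ord_vg(\mathbf a)$.

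For $v\in S$, the Tate uniformization lifts to a unique analytic homomorphism $s_v:\Gm\to\cG_P$ with $s_v(q_v)=u_v(P)^{-1}$. It sends $\ZZ_v^\times$ to integral points.

Given $Q\in E^\dagger_t$, choose a lift $\tilde Q\in\cG_P(\QQ)$. For $v\in S$ put $\tilde Q_v=s_v(u_v(Q))$. For $v\notin S$ let $\tilde Q_v\in\cG_P(\ZZ_v)$ be a lift of $Q$, chosen to reduce to the identity if $v\mid t$. Define
\[
\langle P,Q\rangle=\rec\bigl((\tilde Q/\tilde Q_v)_v\bigr),\qquad\rec:\mathbb A_f^\times/\QQ^\times=\widehat\ZZ^\times/\{\pm1\}\lra G_M,
\]
where $\rec$ is reduction modulo $M$. Thus $\rec_v(v)=\sigma_v^{-1}$ for $v\nmid M$. The pairing is bilinear and compatible with change of $t$, and
\begin{equation}\label{eq:qpair}
\langle q_v,Q\rangle=\rec_v(u_v(Q)),\qquad\langle P,q_v\rangle=\rec_v(u_v(P))\qquad(v\in S).
\end{equation}

\subsection{Leading terms of determinants}

\begin{prop}\label{prop:leading}
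Assume that $\Sha[p^\infty]$ is finite. To each square matrix $\phi$ representing $\wC$ one can attach $e(\phi)\in\ZZ_p$ with the following properties.
\begin{itemize}
\item[(a)] We have $\det\phi\in I^r$ and $\det\phi\equiv e(\phi)\,\cR_{S,t}\pmod{I^{r+1}}$.
\item[(b)] If $\ell\notin\Sigma$, and $\phi'$ represents the complex of the layer $M_S\cdot t\ell$ and lifts \eqref{eq:block}, then $e(\phi')=e(\phi)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\phi_0=\phi\bmod I$. Its kernel $\wH^1$ and its cokernel $\wH^2$ are the cohomology groups of the Selmer complex over $\QQ$. For every $v$ the map $H^0(U_v)\to H^0(\QQ_v,T)$ is onto. An element of $\wH^1$ is therefore a global class together with lifts of its localizations to the groups $H^1(U_v)$. As $\Sha[p^\infty]$ is finite, Kummer theory gives $\wH^1=E_t^\dagger\otimes\ZZ_p$.

\emph{Functionals on $\wH^2$.} For $P\in E^\dagger$ consider the sequence $0\to\ZZ_p(1)\to T_p\cG_P\to T\to0$. We put local conditions on its first two terms. At $v\in S$ take $0$ and $C^\bullet(\QQ_v,\ZZ_p(1)_R)$, the latter mapped by $s_v$. At $v\mid t$ take $0$ for both. At the other places imitate (iii), using the integral points (at $\infty$, the real points) of $\Gm$ and of $\cG_P$. We obtain a short exact sequence of Selmer complexes over $R$, compatible with base change. Let $\partial_P$ be its connecting map. Over $\QQ$ the complex for $\ZZ_p(1)$ has $H^3=H^3_c(\GS,\ZZ_p(1))=\ZZ_p$, so we get $\partial_P:\wH^2\to\ZZ_p$.

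Take for the basis $P_i$ of $E^\dagger$ the periods $q_v$ together with lifts of a basis of $E(\QQ)$ modulo torsion. We claim that the $\partial_{P_i}$ form a basis of $\Hom(\wH^2,\ZZ_p)$. There is an exact sequence
\[
\bigoplus_vH^1(U_v)\lra H^2_c(\GS,T)\lra\wH^2\lra\bigoplus_{v\in S}H^2(\QQ_v,\ZZ_p(1))\lra0.
\]
Poitou--Tate duality gives $\Hom(H^2_c(\GS,T),\ZZ_p)=H^1(\GS,T)$. The classes orthogonal to all $H^1(U_v)$ form the compact Selmer group, which is $E(\QQ)\otimes\ZZ_p$. So we have an exact sequence
\[
0\lra\ZZ_p^S\lra\Hom(\wH^2,\ZZ_p)\lra E(\QQ)\otimes\ZZ_p.
\]
On $H^2_c$, the map $\partial_P$ is cup product with the class of the extension $T_p\cG_P$, so $\partial_P$ maps to $\pm P$. For $P=q_v$ the extension is split and $s_v$ differs from the splitting by $u\mapsto u^{-1}$. Hence $\pm\partial_{q_v}$ is the standard basis vector of $\ZZ_p^S$ at $v$. This proves the claim.

\emph{The Bockstein map.} The map $x\mapsto\phi x\bmod I^2$ is the Bockstein map $\beta:\wH^1\to\wH^2\otimes I/I^2$, and it anticommutes with $\partial_P$. Let $Q\in E_t^\dagger$, and choose $\tilde Q$ integral outside $\Sigma$. The Kummer cocycles of $\tilde Q$ and of the $\tilde Q_v$ lift the components of the class of $Q$. So $\partial_P(Q)$ is, up to sign, the image of $(\tilde Q/\tilde Q_v)_v\in\bigoplus_vH^1(\QQ_v,\ZZ_p(1))$. On $H^1(\QQ_v,\ZZ_p(1))$ the Bockstein map is cup product with the tautological character, and its invariant is the local reciprocity map. Therefore
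\begin{equation}\label{eq:bock}
\partial_P(\beta Q)=\eta\,(\langle P,Q\rangle-1)\quad\text{in }I/I^2,
\end{equation}
for a universal sign $\eta$ whose value will not matter.

\emph{Conclusion.} Choose bases in which $\phi_0=\mathrm{diag}(0_r,B)$, the first $r$ source vectors being the $Q_j$ and the first $r$ target coordinates being the $\partial_{P_i}$. We see that there is a unique $e(\phi)\in\QQ_p$ such that, for every matrix $Y$ over $\ZZ_p$,
\begin{equation}\label{eq:e}
\det(\phi_0+\epsilon Y)=\eta^re(\phi)\,J\det\bigl(\partial_{P_i}(YQ_j)\bigr)\,\epsilon^r+O(\epsilon^{r+1}).
\end{equation}
The first $r$ rows and the first $r$ columns of $\phi$ have entries in $I$. The same expansion, with \eqref{eq:bock}, thus gives the congruence in (a). Moreover $e(\phi)J$ is a unit multiple of $\det B$, hence of $\#\wH^2_{\mathrm{tor}}$. Enlarging the local conditions at all $v\notin S$ to $E(\QQ_v)$ shows that the $p$-part of the cokernel of \eqref{eq:coker} embeds in $\wH^2$. So $e(\phi)\in\ZZ_p$.

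The right side of \eqref{eq:e} is unchanged if the $Q_j$ are replaced, both in $J$ and in the determinant, by a basis of $E^\dagger_{t\ell}$. The map between the two Selmer complexes is compatible with the $\partial_P$. Apply \eqref{eq:e} to $\phi'$ and $\mathrm{diag}(0,Y)$. The left side is multiplied by $\det(\Fr_\ell-1\mid T)=n_\ell$, and so is $J$. This proves (b).
\end{proof}

\section{Beilinson--Kato elements}\label{s:BK}

\subsection{Kato's classes}
Let $m$ be squarefree and prime to $p$, and let $\Sigma$ consist of the places dividing $pmN\infty$. Let $F_\infty$ be the largest pro-$p$ subextension of $\QQ(\mu_{mp^\infty})^+/\QQ$. Its Galois group is $\Gamma\times\Delta$, where $\Delta$ is finite and $\Gamma$ is generated by the image $\gamma$ of $1+2p\in\ZZ_p^\times$. Put $\LL=\ZZ_p[[\Gamma\times\Delta]]$ and let $\iota$ be the involution inverting group elements. The ring $\LL$ is Cohen--Macaulay, so an element of its total ring of fractions lies in $\LL$ if it does so locally at every prime of height one. Only one such prime $\fp$ contains $p$, and $\LL/\fp=\FF_p[[\Gamma]]$.

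The constructions of \S\ref{ss:complexes} pass to $\LL$ when $U_p$ is zero or of type (i). Represent $C$ by $\phi:\LL^d\to\LL^{d+1}$ and define a functional on $H^2(C)$ by
\[
b(x)=\det(\phi\,|\,x).
\]
By global duality a class $z\in H^1(\GS,T_\LL)$ defines the $\LL$-linear functional $x\mapsto\varprojlim\sum_\sigma\langle\sigma z,x\rangle\sigma$ on $H^2_c(\GS,T_\LL)$. It factors through $H^2(C)$, which is a quotient of $H^2_c$ by a module killed by $2$. We use the same letter for a class and its functional. We need two results of Kato \cite{Ka}.

\smallskip
\noindent\textbf{(K1)} \emph{Let $c>1$ be prime to $6pN$ with $c\equiv1\pmod N$, and put $\alpha=(c^2-c\sigma_c^{-1})^2$. There are a stable lattice $T^\bullet\subset T\otimes\QQ_p$ and, for $m$ prime to $c$, classes ${}_cz_m\in H^1(\GS,T^\bullet_\LL)$ such that
\[
\sum_\sigma\chi(\sigma)\,\sigma\exp^*_\omega({}_cz_m)=\chi(\alpha)\,\frac{L_\Sigma(E,\chi,1)}{\Omega}
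\]
for all $\chi$ of finite order. For $\ell\nmid cpmN$, the corestriction of ${}_cz_{m\ell}$ is $\Eul_\ell(\sigma_\ell^{-1})\,{}_cz_m$. If $W$ is irreducible, then $T^\bullet=T$. Otherwise $p$ is odd, and $T^\bullet$ and $T$ have the same minus part for complex conjugation.}
\smallskip

Here $L_\Sigma$ omits the Euler factors in $\Sigma$. The classes are those of \cite[(8.1.3)]{Ka} attached to elements of $\mathrm{SL}_2(\ZZ)$; see Proposition 8.12 and Theorems 6.6 and 9.7 there. The lattice $T^\bullet$ comes from the cohomology of $Y_1(N)$, and we have rescaled it.

We explain the period. The Betti classes attached to $\mathrm{SL}_2(\ZZ)$ generate the lattice \cite[Theorem 13.6]{Ka}. Take a combination whose value on the identity component of $E(\RR)$ is $1$, and corestrict the resulting class to $F_\infty$. This gives (K1) with the period of that component in place of $\Omega$. The difference matters only if $p=2$ and $E(\RR)$ is disconnected. In that case the Betti class can be taken invariant under complex conjugation. The class over $\QQ(\mu_{m2^\infty})$ then has zero dual exponential at all odd characters. Iwasawa cohomology is torsion-free of rank one, and the dual exponential does not vanish identically on any component \cite[Theorems 12.4 and 13.5]{Ka}. So the class is fixed by $\sigma_{-1}$. It is thus a restriction from the real subfield, and its corestriction is twice an integral class, as required.

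The element $\alpha$ is not in $\fp$ and does not vanish at any character of finite order. We write $z_m$ for the functional ${}_cz_m$ divided by $\alpha$. It does not depend on $c$.

\smallskip
\noindent\textbf{(K2)} \emph{We have $z_m=\lambda_mb$ for a unique $\lambda_m$ in the total ring of fractions of $\LL$. For every prime $\mathfrak P\ne\fp$ of height one,
\[
\ord_{\mathfrak P}\lambda_m\ge-\,\mathrm{length}\,H^2(\QQ_p,T_\LL)^\iota_{\mathfrak P}.
\]}

This is \cite[Theorems 12.4 and 12.5(3)]{Ka}, applied to the twists of $f$ by the characters modulo $m$. To translate, note that the index of $b$ in $\Hom(H^2(C),\LL)$ at $\mathfrak P$ is the length of $H^2(\GS,T_\LL)^\iota_{\mathfrak P}$. Omitting the Euler factor at a prime $v\neq p$ adds the length of $H^2(\QQ_v,T_\LL)$ to both sides of Kato's inequality.

\subsection{Integrality}

\begin{thm}\label{thm:integral}
We have $\lambda_m\in\LL$.
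\end{thm}

We first work at $\fp$. Put $O=\LL/\fp$ and let $k$ be its field of fractions. Write $W_O$ and $W_k$ for the base changes of $T_\LL$, and $W'_O$ and $W'_k$ for their Tate duals. The group $H^0(\QQ_v,W_k)$ vanishes for finite $v$, and it comes from $U_\infty$ for $v=\infty$. Hence $H^1(C\otimes k)$ embeds in $H^1(\GS,W_k)$, and its classes are trivial at all finite $v\in\Sigma$. By duality, the dual of $H^2(C\otimes k)$ embeds in $H^1(\GS,W'_k)$.

\begin{lemma}\label{lem:reducible}
If $W$ is not absolutely irreducible, then $\lambda_m\in\LL_\fp$.
\end{lemma}

\begin{proof}
Let $L$ be the abelian field generated by $\mu_{2p}$ and cut out by the semisimplification of $W$. The theorem of Ferrero and Washington \cite{FW} gives $H^2(G_{L,\Sigma},k)=0$, and so $H^2(G_{L,\Sigma},W'_k)=0$. By duality the classes of $H^1(C\otimes k)$ vanish over $L$. As $H^0(L,W_k)=0$, they vanish. So $\phi$ is split injective over $\LL_\fp$, and $b$ generates $\Hom(H^2(C),\LL)_\fp$.

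It remains to see that ${}_cz_m\in H^1(\GS,T_\LL)_\fp$. We may assume $p$ odd, and then $p\nmid[L:\QQ]$. Each composition factor $\xi$ of $T/(T\cap T^\bullet)$ or of $T^\bullet/(T\cap T^\bullet)$ is an even character. The complex $\mathbf R\Gamma(\GS,\xi\otimes k)$ has $H^0=H^2=0$ and Euler characteristic zero, so it is acyclic. The two lattices therefore have the same cohomology at $\fp$.
\end{proof}

\begin{lemma}\label{lem:irreducible}
If $W$ is absolutely irreducible, then $\lambda_m\in\LL_\fp$.
\end{lemma}

\begin{proof}
We add tame variables until the maximal minors of $\phi$ generate an ideal of height two. Choose bases $y_1,\dots,y_e$ of $H^1(C\otimes k)$ and $x_0,\dots,x_e$ of the dual of $H^2(C\otimes k)$. After scaling, they are defined over $O$ and represented by cocycles with values in $W_O$ and $W_O'$.

\emph{Step 1: the derivative of $\phi$ in a tame direction.} Let $(x,y)$ be one of the pairs $(x_i,y_j)$. For finite $v\in\Sigma$ we have $y|_v=dw_v$. So $y\cup x$ is trivial at these places, and by class field theory $y\cup x=d\kappa$ for a cochain $\kappa$ on $\GS$ with values in $\mu_p\otimes O$. The cocycle $\kappa_v=\kappa-w_v\cup x$ defines an element of $\QQ_v^\times\otimes O$. After modifying $\kappa$ by $\Sigma$-units, all these elements have valuation zero. For $g$ fixing $\mu_p$ and with $g-1$ invertible on $W$, put
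\[
h_g(x,y)=\kappa(g)-\bigl\langle(g-1)^{-1}y(g),\,x(g)\bigr\rangle.
\]
Having fixed $\mu_p\cong\FF_p$, we regard $h_g$ as an $(e+1)\times e$ matrix over $O$. It is continuous in $g$.

Let $\ell\notin\Sigma$ be a prime, congruent to $1$ modulo $2p$, whose Frobenius is such an element. The local cohomology of $W$ at $\ell$ vanishes, so adding $\ell$ to $\Sigma$ does not change $C$. Let $\psi:G_\ell\to\FF_p$ be onto, and let $\beta_\psi$ be the Bockstein map of $C\otimes O$ in the direction $\psi$. It is cup product with $\pm\psi$, so
\[
x(\beta_\psi y)=\pm\sum_v\inv_v(\psi\cup\kappa_v).
\]
There is no term at $\infty$, since $\psi$ is even. The terms at finite $v\in\Sigma$ vanish, since $\psi$ is unramified there and $\kappa_v$ has valuation zero. At $\ell$ we have $w_\ell=(\Fr_\ell-1)^{-1}y(\Fr_\ell)$, and $\kappa_\ell$ is unramified. So the matrix of $\beta_\psi$ is $h_{\Fr_\ell}$ up to a factor in $\FF_p^\times$, which we absorb into $\psi$.

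\emph{Step 2: these derivatives span all matrices.} Some $g_0$ fixing $\mu_{p^\infty}$ has $g_0-1$ invertible on $W$. Otherwise $\Gal(\overline\QQ/\QQ(\mu_{p^\infty}))$ would act on $W$ unipotently, hence trivially, and the image of Galois would be abelian.

Let $H\subset\GS$ be the subgroup fixing $W$ and $\mu_{p^\infty}$. The quotient by $H$ has a central element acting on $W_k$ and $W'_k$ by scalars different from $1$. So restriction to $H$ is injective on $H^1$ of either module. The two modules are absolutely irreducible, and they are not isomorphic because their determinants differ. It follows that the values of $(x_0,\dots,x_e,y_1,\dots,y_e)$ on $H$ span $(W'_k)^{e+1}\oplus W_k^e$ over $k$.

For $g,g'\in H$, the cocycles $x$ and $y$ vanish on the commutator $u=(g'g)^{-1}gg'$. The equation $d\kappa=y\cup x$ then gives
\[
h_{g_0u}(x,y)-h_{g_0}(x,y)=\kappa(u)=\langle y(g'),x(g)\rangle-\langle y(g),x(g')\rangle.
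\]
By bilinearity these differences span all $(e+1)\times e$ matrices. So there are $g_1,\dots,g_s\in g_0H$ such that the matrices $h_{g_i}$ span this space over $k$.

\emph{Step 3: patching.} For each $n$ choose distinct primes $\ell_{i,n}\equiv1\pmod{2p^n}$, not dividing $cmN$, whose Frobenius elements tend to $g_i$ as $n\to\infty$. Adjoin to $F_\infty$ the fields of degree $p^n$ and conductor $\ell_{i,n}$. The coefficient ring becomes $\LL[[X_1,\dots,X_s]]/((1+X_i)^{p^n}-1)$. Over it, the complex $C$ is represented by a lift $\phi_n$ of $\phi$. The Euler factors at the $\ell_{i,n}$ are units. So (K1) provides a row vector $\mathbf z_n$ which lifts ${}_cz_m$ and satisfies $\mathbf z_n\phi_n=0$.

Lift $\phi_n$ and $\mathbf z_n$ to the compact ring $\LL[[X]]$ and pass to a convergent subsequence. The limits satisfy $\mathbf z_\infty\phi_\infty=0$, and they specialize at $X=0$ to ${}_cz_m$ and $\phi$.

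Let $\mathcal A$ be the localization of $\LL[[X]]$ at $(\fp,X_1,\dots,X_s)$. Over $\mathcal A$, the matrix $\phi_\infty$ is equivalent to the sum of an identity matrix and an $(e+1)\times e$ matrix with entries in the maximal ideal. By Step 1 the linear part of the latter modulo $\fp$ is $\sum X_ih_{g_i}$. By Step 2 its entries form part of a regular system of parameters of $\mathcal A/\fp\mathcal A$. If $e>0$, its maximal minors therefore generate an ideal of height two in $\mathcal A/\fp\mathcal A$. Since $\fp$ is the radical of $(p)$ and $\mathcal A$ is Cohen--Macaulay, the ideal $\mathfrak j\subset\mathcal A$ of maximal minors of $\phi_\infty$ has grade at least two. If $e=0$, then $\mathfrak j=\mathcal A$.

By the Hilbert--Burch theorem, $b_\infty=\det(\phi_\infty\,|\,\cdot\,)$ identifies the cokernel of $\phi_\infty$ with $\mathfrak j$. Moreover $\Hom(\mathfrak j,\mathcal A)=\mathcal A$. Hence $\mathbf z_\infty\in\mathcal A\,b_\infty$, and setting $X=0$ gives ${}_cz_m\in\LL_\fp\,b$.
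\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
We must exclude the poles allowed by (K2). For $g\in G_{\QQ_p}$ put $A_g(X)=\det(1-Xg\mid T(-1))$. The module $H^2(\QQ_p,T_\LL)$ is a quotient of $T_\LL(-1)/(1-g)$. So (K2) and the two lemmas give $A_g(g)\lambda_m\in\LL$.

Apply this to an element $g_1$ of inertia with cyclotomic character $1+2p$, and to a Frobenius element $g_2$ fixing $\mu_{p^\infty}$. Their images are $\gamma$ and an element $\sigma\in\Delta$. Put $a=A_{g_1}(\gamma)$, and let $\rho_m$ be the class of $a\lambda_m$ in $\LL/(a)$. We must show that $\rho_m=0$.

The module $\LL/(a)$ is finite free over $\ZZ_p[\Delta]$, and $A_{g_2}(\sigma)\rho_m=0$. Choose $j$ such that $\sigma^{p^j}=1$ in $\Delta$ and $p^j$ kills every root of $A_{g_2}$ in $\mu_{p^\infty}$. Now pass from $m$ to $m\ell$ with $\ell\notin\Sigma$. The element $\rho_{m\ell}$ is killed by $A_{g_2}(\sigma)$, so it is fixed by the group $H_\ell$ generated by $\sigma^{p^j}$. By freeness it is a norm for $H_\ell$. By \eqref{eq:block} and (K1), it projects to a unit multiple of $\rho_m$. So $\rho_m$ is divisible by $\#H_\ell$. If $\ell$ divides the value at $p$ of the $p^i$-th cyclotomic polynomial, then $p$ has order $p^i$ modulo $\ell$. Thus $\#H_\ell$ is unbounded, and $\rho_m=0$.
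\end{proof}

\subsection{The Coleman map and modular elements}
Let $M=M_SM_0$ be a layer. By the Hecke relations, a character $\chi$ of $G_M$ of conductor $f_\chi$ and Gauss sum $\tau(\chi)$ satisfies
\begin{equation}\label{eq:interp}
\chi(\theta_M)=\tau(\chi)\frac{L(E,\bar\chi,1)}{\Omega}\prod_{v\mid M,\ v\nmid f_\chi}\bigl(a_v-\chi(v)-\mathbf 1_N(v)\bar\chi(v)\bigr).
\end{equation}
Here $L(E,\chi,s)=\sum a_n\chi(n)n^{-s}$. For $t\mid M_0$ define an element $\Theta_{S,t}$ of the group algebra of $G_{M_St}$ by
\begin{equation}\label{eq:Theta}
\chi(\Theta_{S,t}^\iota)=\mathfrak g(\bar\chi)\,\frac{L(E,\chi,1)}{\Omega}\prod_{v\mid t}\Eul_v(\chi(v))\prod_{v\in S}(1-\chi(v)),
\end{equation}
where $\mathfrak g(\chi)=\tau(\chi)\prod_{v\mid M_St,\,v\nmid f_\chi}(-\chi(v))$. Evaluating at characters and using \eqref{eq:interp}, one finds
\begin{equation}\label{eq:thetaTheta}
\theta_M=\sum_{t\mid M_0}\Theta_{S,t}\prod_{v\mid M_0/t}\frac{a_v-\mathbf 1_N(v)\sigma_v^{-1}}{v}\,\nu_v,
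\end{equation}
where $\sigma_v$ is any Frobenius element at $v$. By induction, the $\Theta_{S,t}$ have rational coefficients whose denominators are bounded independently of $M_S$.

\begin{prop}\label{prop:div}
In the setting of Section~\ref{s:selmer}, let $\phi$ represent $\wC$. Then the image of $\Theta^\iota_{S,t}$ in $\QQ_p[G]$ lies in $R\det\phi$.
\end{prop}

\begin{proof}
Let $m$ be the product of the primes $v\ne p$ dividing $M$, so that $F\subset F_\infty$. Let $\delta\in H^1(U_p)$, and let $C_\delta$ be obtained from $C$ by imposing at $p$ the local condition $\delta:R[-1]\to U_p$. A matrix for $C_\delta$ is obtained from one for $C$ by appending, as a column, the image of $\delta$ in $H^2(C)$. Its determinant is thus $b(\delta)$. By Theorem~\ref{thm:integral}, (K1) and the adjointness of $\exp^*$ and $\exp$,
\begin{equation}\label{eq:zdelta}
\chi(\lambda_m)\,\chi(b(\delta))=\pm\frac{L_\Sigma(E,\chi,1)}{\Omega}\sum_\sigma\bar\chi(\sigma)\,\sigma\log_\omega\delta,
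\end{equation}
with a sign independent of $\chi$. There is also an exact triangle
\begin{equation}\label{eq:triangle}
C_\delta\lra\wC\lra\mathrm{Cone}(\delta)\oplus\bigoplus_{v\ne p,\infty}U_v.
\end{equation}

\emph{Suppose $p\notin S$.} Then $F\subset\QQ(\mu_m)$, and the trace of $\zeta_m=e^{2\pi i/m}$ generates a normal integral basis of $F$. Choose $\delta\in E_2(F\otimes\QQ_p)$ whose logarithm is $p^2$ times this trace. The sum in \eqref{eq:zdelta} is $p^2\mathfrak g(\bar\chi)$, and $\mathrm{Cone}(\delta)$ is the module of Lemma~\ref{lem:local}(c). If the terms of \eqref{eq:triangle} are acyclic at $\chi$, that lemma gives
\begin{equation}\label{eq:divchi}
\chi(\lambda_m\det\phi)\doteq\chi(\Theta^\iota_{S,t}).
\end{equation}
Otherwise either $\chi(v)=1$ for some $v\in S$, or the third term is acyclic and $\chi(b(\delta))=0$. In the first case both sides of \eqref{eq:divchi} vanish, because $H^2(\wC)$ surjects onto $H^2(U_v)$. In the second case both sides vanish by \eqref{eq:zdelta}. So \eqref{eq:divchi} holds for all $\chi$.

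\emph{Suppose $p\in S$.} We work over $\LL$, where the $\Theta_{S,t}$ define an element of $\LL[1/p]$. Let $\tilde\LL$ be the Iwasawa algebra of $\QQ(\mu_{mp^\infty})/\QQ$. Let $\mathcal U$ be the module of norm-coherent semi-local principal units at $p$ in this tower, and let $Z$ be the permutation module on the primes above $p$. Coleman's theory \cite{Co} (see also \cite{Fl} for $p=2$) gives an exact sequence
\[
0\lra Z(1)\lra\mathcal U\xrightarrow{\ \Col\ }\tilde\LL\lra Z(1)\lra0,
\]
where $\log u_j-p^{-1}\log u_{j-1}=\Col(u)\,\zeta_{mp^j}$ for $u=(u_j)$ and $j\geq2$. The element $a=\gamma-(1+2p)$ kills $Z(1)$, so we may choose $\delta\in\mathcal U$ with $\Col(\delta)=a$.

The complex $\mathbf R\Gamma(\QQ_p,\ZZ_p(1)_{\tilde\LL})$ has $H^1/\mathcal U\cong Z$ and $H^2\cong Z$. So the cone of $\delta$ is acyclic at the height one primes containing $p$. At any other height one prime, the length of its $H^1$ exceeds that of its $H^2$ by the order of $a$. Its determinant is therefore $a^{-1}$ up to a unit, and this persists after base change to $\LL$.

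The pull-back of $\omega$ to $\Gm$ is a $p$-adic unit times $du/u$. For $\chi$ of large conductor, the sum in \eqref{eq:zdelta} is thus $\chi(a)\mathfrak g(\bar\chi)$ times this unit. As before, \eqref{eq:triangle} and Lemma~\ref{lem:local} give \eqref{eq:divchi}, now for almost all $\chi$ of finite order. These characters separate the elements of $\LL[1/p]$. It remains to project to $R$.
\end{proof}

\section{Height formulas}\label{s:formulas}

In this section all group ring elements are projected to the largest $p$-quotient of the group, unless stated otherwise. Let $\psi:G_\ell\to\ZZ/p^n$ be onto. At any layer divisible by $\ell$, it induces maps $I^j/I^{j+1}\to\ZZ/p^n$ sending $\prod(g_i-1)$ to $\prod\psi(g_i)$. We denote them by $\psi$ as well.

\subsection{Auxiliary primes}

\begin{lemma}\label{lem:aux}
Fix $D\ge1$. There is a constant $c_0$ with the following property. For every $n>c_0$, there is a set of primes $\ell$ of positive density, congruent to $1$ modulo $D$ and modulo $2p^n$, such that for every surjection $\psi:G_\ell\to\ZZ/p^n$ the quantities
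\[
a_\ell,\qquad n_\ell,\qquad\psi(v)\ \ (v\mid N),\qquad\psi(\cR_{\emptyset,\ell})
\]
have $p$-adic valuation at most $c_0$.
\end{lemma}

\begin{proof}
Let $P_1,\dots,P_{r_0}$ be a basis of $E(\QQ)$ modulo torsion and put $k_0=\prod_vc_v$. The fibre product $\cG$ of the $\cG_{P_i}$ over $E$ is an extension by $\Gm^{r_0}$. Lift $k_0P_j$ to $\tilde Q_j\in\cG(\ZZ)$. Let $\xi_j$, $x_j$ and $\kappa_v$ be Kummer cocycles of $P_j$, $\tilde Q_j$ and $v$. For $g\in G_\QQ$, let $Z(g)$ be the quotient of $T_p\cG$ by $(g-1)T_p\cG$ and the elements $x_j(g)$. We look for $g$ fixing $\mu_{Dp^\infty}$ such that
\begin{equation}\label{eq:g}
\mathrm{tr}(g\mid T)\ne0,2,\qquad\kappa_v(g)\ne0\ \ (v\mid N),\qquad Z(g)\text{ is finite}.
\end{equation}

By Serre's theorem \cite{Se}, or by the theory of complex multiplication, $T\otimes\QQ_p$ is absolutely irreducible and the image of Galois contains an open subgroup of a maximal torus. So the first condition can be met. Put $L=\QQ(\mu_D,E[p^\infty])$. The group $\Gal(L/\QQ)$ has a central element acting by scalars of infinite order on $T$ and on $\ZZ_p(1)$. Restriction to $G_L$ is therefore injective on $H^1$ of these modules after inverting $p$. Hence each $\kappa_v$ is a non-zero homomorphism on $G_L$, and $(\xi_j):G_L\to T^{r_0}$ has open image. Multiplying $g$ by an element of $G_L$, we meet the second condition.

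Let $u$ be the commutator of $g_1,g_2\in G_L$. It acts trivially on $T_p\cG$ and is killed by all $\kappa_v$. The element $x_j(u)$ lies in $\ZZ_p(1)^{r_0}$. In terms of the Weil pairing $\mathrm e$, its $i$-th coordinate is
\[
\pm k_0\bigl(\mathrm e(\xi_i(g_1),\xi_j(g_2))-\mathrm e(\xi_i(g_2),\xi_j(g_1))\bigr).
\]
Take $\xi(g_1)$ and $\xi(g_2)$ linearly independent and supported in a single common coordinate. This matrix then has exactly one non-zero entry, which is on the diagonal. So for a suitable product $u$ of commutators, the $x_j(u)$ form a basis of $\QQ_p(1)^{r_0}$. This space is the cokernel of $g-1$ on $T_p\cG\otimes\QQ_p$. Since $x_j(gu^i)=x_j(g)+i\,x_j(u)$, the element $gu^i$ satisfies \eqref{eq:g} for almost all $i$.

Now let $\Fr_\ell$ be close to $g$; by Chebotarev's theorem such primes have positive density. The congruences on $\ell$ hold, and the valuations of $a_\ell$, $n_\ell$ and $\psi(v)$ are bounded. The group $Z(\Fr_\ell)$ is the $p$-part of $\cG(\FF_\ell)/\sum\ZZ\tilde Q_j$, and by Nakayama's lemma it has the same order as $Z(g)$. So the reductions of the points $n_\ell\tilde Q_j$ generate a subgroup of bounded index in $(\FF_\ell^\times)^{r_0}\otimes\ZZ_p$. By the definition of the pairing, their coordinates represent $\langle P_i,n_\ell k_0P_j\rangle$. So $\det\psi\langle P_i,n_\ell k_0P_j\rangle$ has bounded valuation. By \eqref{eq:R}, so has $\psi(\cR_{\emptyset,\ell})$.
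\end{proof}

\subsection{The constant does not depend on the layer}
For $p\nmid t$ put $\cX_{S,t}=\mu(t)t^{-1}\cR_{S,t}$.

\begin{lemma}\label{lem:twolayers}
Assume that $\Sha[p^\infty]$ is finite. Let $M_St$ be a layer with $p\nmid t$, and let $\ell\nmid pM_StN$. Then there is $c\in\ZZ_p$ such that both
\[
\Theta_{S,t}\equiv c\,\cX_{S,t}\qquad\text{and}\qquad\Theta_{S,t\ell}\equiv c\,\cX_{S,t\ell}\pmod{I^{r+1}}.
\]
\end{lemma}

\begin{proof}
Choose $\phi$ and $\phi'$ as in Proposition~\ref{prop:leading}(b). By Proposition~\ref{prop:div} we have $\Theta_{S,t\ell}^\iota=\lambda\det\phi'$ with $\lambda$ integral. Project this to the layer $M_St$. By \eqref{eq:Theta} and \eqref{eq:block},
\[
-\sigma_\ell^{-1}\Eul_\ell(\sigma_\ell)\,\Theta^\iota_{S,t}=\lambda\,\ell\,\sigma_\ell^{-2}\Eul_\ell(\sigma_\ell)\det\phi.
\]
Cancelling the Euler factor gives $\Theta^\iota_{S,t}=-\ell\sigma_\ell^{-1}\lambda\det\phi$. Now apply Proposition~\ref{prop:leading} to both equalities, noting that $\iota$ acts on $I^r/I^{r+1}$ by $(-1)^r$. The factor $-\ell$ is the ratio of $\mu(t)/t$ to $\mu(t\ell)/(t\ell)$.
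\end{proof}

For each large $n$ fix a prime $\ell=\ell_n$ and a character $\psi=\psi_n$ as in Lemma~\ref{lem:aux}. We write $x\approx y$ if $x\equiv y$ modulo $p^{n-O(1)}$, where the implied constant is independent of $n$. We may divide such congruences by quantities of bounded valuation.

\begin{thm}\label{thm:constant}
Assume that $\Sha[p^\infty]$ is finite. There is a unique $\mathbf c_p\in\ZZ_p$ such that $\theta_M\in I^r$ and $\theta_M\equiv\mathbf c_p\Disc_M\pmod{I^{r+1}}$ for every layer $M$.
\end{thm}

\begin{proof}
Let $c_n(S,t)$ be a constant given by Lemma~\ref{lem:twolayers} for the layer $M_St$ and the prime $\ell_n$. Pass to a subsequence along which $c_n(\emptyset,1)$ converges, and call the limit $\mathbf c_p$. Put
\[
B_n=\prod_{v\in S}(-\psi(v))\prod_{v\mid t}\Bigl(-\frac{n_v}{v}\Bigr).
\]
By \eqref{eq:Theta}, the projection of $\Theta_{S,t\ell}$ to the layer $\ell$ is
\[
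\Theta_{\emptyset,\ell}\prod_{v\in S}(1-\sigma_v)\prod_{v\mid t}\bigl(-\sigma_v\Eul_v(\sigma_v^{-1})\bigr).
\]
Hence $\psi(\Theta_{S,t\ell})=B_n\,\psi(\Theta_{\emptyset,\ell})$.

We claim that also $\psi(\cX_{S,t\ell})\approx B_n\,\psi(\cX_{\emptyset,\ell})$. Up to $\approx$, we may compute \eqref{eq:R} with any family $Q_j$ of bounded index. We use the periods $q_v$ together with multiples of a basis of $E(\QQ)$, lifted so that every $u_v$ is a unit. The character $\psi$ is unramified at $S$. By \eqref{eq:qpair}, the row of $q_v$ in the matrix $(\psi\langle P_i,Q_j\rangle)$ has the entry $-c_v\psi(v)$ on the diagonal and zeros elsewhere. The complementary block is the corresponding matrix for the layer $\ell$, because $s_v$ sends units to integral points. Comparing the factors $J$ proves the claim.

Both $B_n$ and $\psi(\cX_{\emptyset,\ell})$ have bounded valuation. The second congruence of Lemma~\ref{lem:twolayers} therefore gives $c_n(S,t)\approx c_n(\emptyset,1)$. Letting $n\to\infty$ in the first congruence, we obtain
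\[
\Theta_{S,t}\equiv\mathbf c_p\,\cX_{S,t}\pmod{I^{r+1}}.
\]

Suppose $p\nmid M_0$ and put $Y_t=\varphi(M_0/t)\cR_{S,t}$. Since $a_v-\mathbf 1_N(v)=v-n_v$, formula \eqref{eq:thetaTheta} gives
\[
\theta_M\equiv\mathbf c_p\sum_{t\mid M_0}\frac{\mu(t)}{t}\,Y_t\prod_{v\mid M_0/t}\frac{v-n_v}{v}.
\]
For $v\mid M_0/t$ the element $\cR_{S,tv}$ projects to $n_v\cR_{S,t}$, so $(v-1)Y_{tv}=n_vY_t$. Hence
\[
\frac{v-n_v}{v}\,Y_t-\frac1v\,Y_{tv}=Y_t-Y_{tv}.
\]
Applying this one prime at a time turns the sum into $\sum\mu(t)Y_t=\Disc_M$.

If $p\mid M_0$, then $G_M$ and $G_{M/p}$ have the same largest $p$-quotient. By \eqref{eq:interp} and \eqref{eq:R}, passing from $M/p$ to $M$ multiplies both sides of the congruence by $p-1-n_p$.

Finally, at the layer $\ell$ the congruence gives
\begin{equation}\label{eq:layerell}
\psi(\theta_\ell)=-\mathbf c_p\,\psi(\cR_{\emptyset,\ell}).
\end{equation}
Letting $n\to\infty$, this determines $\mathbf c_p$.
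\end{proof}

\subsection{The case $\ran=0$}
At the layer $M=1$, Theorem~\ref{thm:constant} reads $L(E,1)/\Omega=\mathbf c_p\prod_vc_v/w_E^2$. So $\mathbf c_p=\San$.

\subsection{The case $\ran=1$}
Let $P_1$ generate $E(\QQ)$ modulo torsion, and put $k_0=\prod_vc_v$ and $P=k_0P_1$. Apply Lemma~\ref{lem:aux} with the integer $D$ of Proposition~\ref{prop:GZ}. That proposition and \eqref{eq:R} give
\[
\psi(\theta_\ell)\approx-\frac{L'(E,1)}{\Omega\,k_0^2\,\hat h(P_1)}\,\psi\langle P,n_\ell P\rangle,\qquad
\psi(\cR_{\emptyset,\ell})\approx\frac{\prod_vc_v}{w_E^2\,k_0^2}\,\psi\langle P,n_\ell P\rangle.
\]
Comparing with \eqref{eq:layerell} and letting $n\to\infty$, we find again that $\mathbf c_p=\San$.

\begin{proof}[Proof of Theorem A]
We have shown that $\San=\mathbf c_p\in\ZZ_p$ for every $p\nmid w_E$. Lift $\Disc_M$ to $I^r\subset A[G_M]$ and consider $\theta_M-\San\Disc_M$. By Theorem~\ref{thm:constant} its augmentation is zero. The group $I/I^{r+1}$ is finite. Its $p$-part is zero if $p$ is invertible in $A$. Otherwise $p\nmid w_E$, and the $p$-part is the corresponding group for the largest $p$-quotient of $G_M$ with coefficients in $\ZZ_p$. So the congruence, and the uniqueness of the constant, follow from Theorem~\ref{thm:constant}.
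\end{proof}

\begin{proof}[Proof of Theorem B]
The quantities $\Omega L_p(E,s)$, $\log_pq_p/\ord_pq_p$ and $h_p(P)/\hat h(P)$ are invariant under isogeny. For odd $p$, divide $E$ repeatedly by a rational point of order $p$. Each dual isogeny has kernel $\mu_p\not\cong\ZZ/p$, so the composite is cyclic and the process stops. We may thus assume $E(\QQ)[p]=0$, and that $P$ generates $E(\QQ)$ modulo torsion.

Apply Theorem~\ref{thm:constant} with $S=\{p\}$ and $M=p^n$, pass to the limit, and evaluate at the character $\sigma_a\mapsto\langle a\rangle^{s-1}$. By \eqref{eq:qpair}, we obtain
\[
L_p(E,s)=\San\cdot\frac{\prod_{v\ne p}c_v}{w_E^2}\cdot\log_pq_p\cdot h_p(P)\,(s-1)^2+O((s-1)^3).
\]
Since $c_p=\ord_pq_p$, this is the asserted formula.
\end{proof}

\begin{proof}[Proof of Corollary C]
The containment follows from Theorem~\ref{thm:constant}. Take $\ell$ as in Lemma~\ref{lem:aux}. By \eqref{eq:interp} and \eqref{eq:layerell}, the value of $\psi$ on the leading term is $\psi(p)\,\San\,\psi(\cR_{\emptyset,\ell})$. This is non-zero once the integer $n$ of that lemma is large.
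\end{proof}

\appendix
\section{A tame Gross--Zagier formula}\label{s:GZ}

\begin{prop}\label{prop:GZ}
Suppose $\ran=1$, and let $P\in E(\QQ)$ be a point of infinite order lying in every $E_0(\QQ_v)$. There are positive integers $D$ and $B$ with the following property. For almost all primes $\ell\equiv1\pmod D$, all $p^n\mid\ell-1$ and all homomorphisms $\psi:G_\ell\to\ZZ/p^n$,
\[
a_\ell\,n_\ell^2\Bigl(\sum_{a\in(\ZZ/\ell)^\times}B[a/\ell]\,\psi(a)+B\,\frac{L'(E,1)}{\Omega\,\hat h(P)}\,\psi\langle P,n_\ell P\rangle\Bigr)=0.
\]
Here $B$ clears the denominators of the rational numbers that appear.
\end{prop}

We compute the intersection number of two cycles on $X_0(N)(\mathbb C)$ in two ways. Their periods give the first term. Counting their crossings gives the finite part of the height of a Heegner divisor, and hence the second term.

\subsection{Heegner divisors}
By \cite{BFH} there is a field $K=\QQ(\sqrt{-D})$ of discriminant $-D$, with character $\varepsilon$, in which all primes dividing $2N$ split and for which $L(E,\varepsilon,1)\ne0$. Let $\mathbf x$ be the sum of the conjugates over $K$ of a Heegner point of conductor one on $X_0(N)$. Put
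\[
\mathbf c=\mathbf x-\deg(\mathbf x)(\infty),\qquad\mathbf d=\mathbf x-\deg(\mathbf x)(0).
\]
Let $\pi:X_0(N)\to E$ be a modular parametrization with Manin constant $c_\pi$, and let $\mathrm{vol}$ be the covolume of the period lattice of $\omega$. In $E(K)\otimes\QQ$ we have $\pi_*\mathbf c=\pi_*\mathbf d=xP$ with $x\in\QQ^\times$. The formula of Gross and Zagier \cite[Theorem V.2.1]{GZ} reads
\begin{equation}\label{eq:GZ}
L'(E,1)\,L(E,\varepsilon,1)=\frac{4\,\mathrm{vol}\cdot x^2\,\hat h(P)}{c_\pi^2\sqrt D}.
\end{equation}

Call $j\geq1$ \emph{admissible} if it is prime to $ND$ and some inert prime divides it exactly once. Then $\sum_{a\mid j}\varepsilon(a)=0$, and $\mathbf c$ and $T_j\mathbf d$ have disjoint supports. By multiplicity one, a non-zero multiple of $\pi^*\pi_*$ is an integral combination of operators $T_j$ with $j$ prime to $ND$. Multiplying it by $T_q$ for a large inert prime $q$ with $a_q\ne0$, we obtain a finite sum
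\[
\mathfrak t=\sum_mt_mT_m\qquad(t_m\in\ZZ,\ m\text{ admissible})
\]
which acts on the Jacobian as $k\,\pi^*\pi_*$ with $k\ne0$. From now on $\ell\equiv1\pmod D$ is prime to $N$ and to all these $m$.

For $q\mid D$ let $\varepsilon_q$ be the Legendre symbol. An integral matrix $g$ of determinant $jD$, with $j$ admissible, has rank one modulo each $q\mid D$. If $(x_q,y_q)$ spans its row space modulo $q$, we put $w(g)=\prod_{q\mid D}\varepsilon_q(x_qy_q)$. Let $\mathcal M(j)$ be the set of matrices
\[
g=\begin{pmatrix}\alpha&\beta\\-N\gamma&\delta\end{pmatrix},\qquad\alpha,\beta,\gamma,\delta\in\ZZ_{>0},\quad\alpha\delta+N\beta\gamma=jD.
\]
The non-archimedean computation of Gross and Zagier \cite[III.9, IV.4 and V.1]{GZ} gives
\begin{equation}\label{eq:finite}
\sum_{\mathfrak v}i_{\mathfrak v}(\mathbf c,T_j\mathbf d)\log\mathrm N\mathfrak v=\sum_{g\in\mathcal M(j)}w(g)\log(\gamma/\beta),
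\end{equation}
where $\mathfrak v$ runs over the primes of $K$. Indeed, in their notation the left side is
\[
\sum_{\mathcal A}\ \sum_{0<n<jD/N}r_{\mathcal A}(jD-nN)\sum_{\beta\gamma=n}\varepsilon_{\mathcal A}(n,\beta)\log(\gamma/\beta),
\]
where $\mathcal A$ runs over the ideal classes of $K$. The symbol $\varepsilon_{\mathcal A}(n,\beta)$ equals $\varepsilon_{D_1}(\beta)\varepsilon_{D_2}(-N\gamma)\chi_{D_1,D_2}(\mathcal A)$, for the factorization $-D=D_1D_2$ into discriminants with $|D_2|=\gcd(\beta,D)$. The genus character satisfies $\sum_{\mathcal A}\chi_{D_1,D_2}(\mathcal A)r_{\mathcal A}(u)=\sum_{\alpha\delta=u}\varepsilon_{D_1}(\alpha)\varepsilon_{D_2}(\delta)$. Finally $\varepsilon_{D_1}(\alpha\beta)\varepsilon_{D_2}(-N\gamma\delta)=w(g)$.

The identity \eqref{eq:finite} holds for the coefficient of the logarithm of each prime. Since $\ell\equiv1\pmod D$, exchanging the powers of $\ell$ in $\beta$ and $\gamma$ preserves $w(g)$. So $\log\ell$ does not occur. As intersection multiplicities at a good prime are non-negative, $\mathbf c$ and $T_j\mathbf d$ have disjoint reductions above $\ell$. Extend $\psi$ to $\QQ^\times$ by $\psi(\ell)=0$, and put
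\[
\mathcal H(j)=\sum_{g\in\mathcal M(j)}w(g)\,\psi(\gamma/\beta),\qquad
\mathcal H^*(j)=\sum_{g\in\mathcal M(j),\ \ell\nmid\beta\gamma}w(g)\,\psi(\gamma/\beta).
\]

\begin{lemma}\label{lem:heightside}
After multiplication by a non-zero integer independent of $\ell$ and $\psi$,
\[
-n_\ell\sum_mt_m\bigl(\mathcal H^*(m\ell^3)-\mathcal H^*(m\ell)\bigr)=2k\,x^2\,a_\ell\,n_\ell^2\,\psi\langle P,n_\ell P\rangle.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:sieve}
\mathcal H^*(m\ell^3)-\mathcal H^*(m\ell)=\mathcal H(m\ell^3)-4\mathcal H(m\ell^2)+6\mathcal H(m\ell)-4\mathcal H(m).
\end{equation}
Each summand depends only on the prime-to-$\ell$ parts of $\alpha,\beta,\gamma,\delta$. Write $(\alpha\delta,\beta\gamma)=\ell^i(u,u')$ with $u$ and $u'$ not both divisible by $\ell$, so that $u+Nu'=m\ell^eD$ for some $e\geq0$. Put $\nu=\ord_\ell(uu')$, which is zero if $e>0$. The powers of $\ell$ can be distributed among the entries in $(i+1)(i+1+\nu)$ ways. On the right of \eqref{eq:sieve}, the total multiplicity is therefore $0,-1,0,1$ for $e=0,1,2,3$. This proves \eqref{eq:sieve}.

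We have $T_\ell(T_\ell-2)^2\equiv T_{\ell^3}-4T_{\ell^2}+6T_\ell-4$ modulo $\ell-1$, and $T_\ell$ is self-adjoint for N\'eron's symbols. Put $\mathbf a=T_\ell(T_\ell-2)^2\mathbf c$ and $\mathbf b=n_\ell\,\mathfrak t\,\mathbf d$. By \eqref{eq:finite} and \eqref{eq:sieve}, the left side of the lemma is $-\sum_{\mathfrak v\nmid\ell}i_{\mathfrak v}(\mathbf a,\mathbf b)\psi(\mathrm N\mathfrak v)$. The denominators of N\'eron's symbols on $X_0(N)_K$ and $E_K$ are bounded, and we clear them tacitly.

On either curve, consider divisors $\mathbf a',\mathbf b'$ of degree zero whose reductions at each $\mathfrak l\mid\ell$ are disjoint and satisfy $\bar{\mathbf b}'=\dv g_{\mathfrak l}$. Put
\[
(\mathbf a',\mathbf b')_\psi=-\sum_{\mathfrak v\nmid\ell}i_{\mathfrak v}(\mathbf a',\mathbf b')\,\psi(\mathrm N\mathfrak v)+\sum_{\mathfrak l\mid\ell}\psi\bigl(g_{\mathfrak l}(\bar{\mathbf a}')\bigr).
\]
By the product formula and Weil reciprocity, this depends only on the divisor classes. It satisfies the projection formula for $\pi$ term by term. On rational points of $E$ it equals $2\psi\langle\,,\rangle$, by \S\ref{ss:heights}.

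The class of $\mathbf b$ is $k\,\pi^*(n_\ell\pi_*\mathbf d)$, which is trivial modulo each $\mathfrak l$. The divisor $\bar{\mathbf c}$ is rational over $\FF_\ell$. So the Eichler--Shimura congruence gives $\bar{\mathbf a}=(\ell+1)(\ell-1)^2\,\bar{\mathbf c}$ as divisors, and the terms at $\mathfrak l$ in $(\mathbf a,\mathbf b)_\psi$ vanish. The left side of the lemma is therefore
\[
(\mathbf a,\mathbf b)_\psi=k\,a_\ell(a_\ell-2)^2\,(\pi_*\mathbf c,\ n_\ell\,\pi_*\mathbf d)_\psi.
\]
To conclude, note that $a_\ell-2\equiv-n_\ell\pmod{p^n}$, and that $\pi_*\mathbf c$ and $\pi_*\mathbf d$ equal $xP$ after multiplication by a fixed integer.
\end{proof}

\subsection{Intersections of modular symbols}
Let $\chi=1+\epsilon\psi$, an even character modulo $\ell$ with values in $(\ZZ/p^n)[\epsilon]/(\epsilon^2)$. By Wilson's theorem $\sum_a\chi(a)=0$. So the sums of geodesics
\[
Z_1=\sum_{a\in(\ZZ/\ell)^\times}\chi(a)\Bigl\{\frac a\ell,\infty\Bigr\},\qquad
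Z_2=\sum_{b\in(\ZZ/\ell^2D)^\times}\chi(b)\varepsilon(b)\Bigl\{\frac b{\ell^2D},\infty\Bigr\}
\]
are closed cycles on $X_0(N)(\mathbb C)$. They meet only the cusps $0$ and $\infty$.

\begin{lemma}\label{lem:crossing}
For admissible $m$ prime to $\ell$, the coefficient of $\epsilon$ in $\chi(N)\,(Z_1\cdot T_mZ_2)$ is $-2\bigl(\mathcal H^*(m\ell^3)-\mathcal H^*(m\ell)\bigr)$.
\end{lemma}

\begin{proof}
\emph{Crossings away from the cusps.} Put $\mathcal J=\{0,\infty\}$, $h_a=\left(\begin{smallmatrix}1&a\\0&\ell\end{smallmatrix}\right)$ and $h'_b=\left(\begin{smallmatrix}1&b\\0&\ell^2D\end{smallmatrix}\right)$. These crossings contribute
\[
\sum_{a,b,h}\chi(a)\chi(b)\varepsilon(b)\,\bigl(h_a\mathcal J\cdot h\,h'_b\mathcal J\bigr).
\]
Here $h$ runs modulo $\pm1$ over the integral matrices of determinant $m$ whose lower left entry is divisible by $N$, and the intersections are taken in the upper half plane. Put
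\[
g=\ell\,h_a^{-1}h\,h_b'=\begin{pmatrix}\alpha&\beta\\ \kappa&\delta\end{pmatrix},\qquad\kappa=-N\gamma.
\]
This is an integral matrix of determinant $m\ell^3D$, and the crossing number is $\mathcal J\cdot g\mathcal J$. Conversely, such a $g$ arises from $(a,b)$ exactly when
\begin{equation}\label{eq:cond}
\alpha+a\kappa\equiv0\ (\ell),\qquad\delta\equiv b\kappa\ (\ell^2D),\qquad\beta-b\alpha+a(\delta-b\kappa)\equiv0\ (\ell^3D).
\end{equation}
Modulo $D$ these conditions say that $(1,b)$ spans the row space of $g$. This gives the weight $\varepsilon(b)=w(g)$. It also shows that $g$ is neither diagonal nor antidiagonal, so the two cycles have no geodesic in common. At $\ell$ we use the identity
\begin{equation}\label{eq:identity}
\kappa\bigl(\beta-b\alpha+a(\delta-b\kappa)\bigr)=(\alpha+a\kappa)(\delta-b\kappa)-\det g.
\end{equation}

Suppose $\ell\nmid\kappa$. The first two conditions determine $a$ and $b$, and the third follows from \eqref{eq:identity}. The weight at $\ell$ is $\chi(\alpha\delta/\kappa^2)=\chi(\beta/\kappa)$ if $\ell\nmid\beta$, and zero otherwise.

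Suppose $\ell\mid\kappa$. Then \eqref{eq:cond} forces $g=\ell g'$ with $\det g'=m\ell D$; we mark the entries of $g'$ with primes. The conditions imply $(\beta',\delta')\equiv b(\alpha',\kappa')\pmod\ell$, which determines $b$ modulo $\ell$. If $\alpha'+a\kappa'\not\equiv0$, exactly one lift of $b$ modulo $\ell^2$ satisfies the third condition. If $\alpha'+a\kappa'\equiv0$, none does, by \eqref{eq:identity} for $g'$. Since $\sum_a\chi(a)=0$, the weight at $\ell$ is $-\chi(\beta'/\kappa')$ if $\ell\nmid\beta'\kappa'$, and zero otherwise.

The geodesic $g\mathcal J$ runs from $\beta/\delta$ to $\alpha/\kappa$. It crosses $\mathcal J$ exactly when $\alpha\delta>0>\beta\kappa$, and we normalize $\alpha,\delta>0$. The crossing number is $+1$ if $\beta>0$. Changing the signs of $\beta$ and $\kappa$ reverses both the crossing number and $w(g)$. So the total contribution is $2(\Phi(m\ell^3)-\Phi(m\ell))$, where
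\[
\Phi(j)=\sum_{g\in\mathcal M(j),\ \ell\nmid\beta\gamma}w(g)\,\chi\Bigl(\frac{\beta}{N\gamma}\Bigr).
\]
This gives the asserted coefficient, provided that the cusps contribute nothing.

\emph{The cusps.} On a small circle $\RR/\ZZ$ around $\infty$, the cycles $Z_1$ and $Z_2$ cut out divisors $\xi_1$ and $\xi_2$ of degree zero. The cycle $T_mZ_2$ cuts out $\sum_{ad=m}[d]^*[a]_*\xi_2$. The contribution of the cusp is the linking number $\mathrm{lk}$ of the two divisors on the circle, and this satisfies the projection formula. We have $[d]_*\xi_1=\chi(d)^{-1}\xi_1$ and $[a]_*\xi_2=\chi(a)^{-1}\varepsilon(a)\xi_2$. So the contribution is
\[
\chi(m)^{-1}\,\mathrm{lk}(\xi_1,\xi_2)\sum_{a\mid m}\varepsilon(a)=0.
\]
The Fricke involution commutes with $T_m$ and exchanges the two cusps. For $e$ prime to $N$, it carries the geodesic $\{a/e,\infty\}$ to $\{\infty,a'/e\}$, where $aa'N\equiv-1\pmod e$. Up to scalars it thus replaces $\chi$ by $\chi^{-1}$ in $Z_1$ and $Z_2$. So the cusp $0$ contributes nothing either.
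\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:GZ}]
Lift $\psi$ to an even function $\tilde\psi$ with values in $\ZZ$, and put $\vartheta=\sum_a\tilde\psi(a)[a/\ell]$. The cycle $Z_1$ is homologous to the reduction of $A_0+\epsilon A_1$, where
\[
A_0=\sum_a\{a/\ell,0\},\qquad A_1=\sum_a\tilde\psi(a)\{a/\ell,0\}
\]
are integral cycles. Since $L(E,1)=0$, the periods of $\omega$ on $\pi_*A_0$ and $\pi_*A_1$ are $0$ and $-c_\pi\Omega\vartheta$. Modulo $\epsilon$, the cycle $Z_2$ is the reduction of $\sum_b\varepsilon(b)\{b/\ell^2D,\infty\}$. By the Hecke relations, the image of the latter on $E$ has period
\[
-c_\pi\bigl(a_\ell(a_\ell-2)-\ell+1\bigr)\,i\sqrt D\,L(E,\varepsilon,1).
\]
Two cycles on $E(\mathbb C)$ with periods $z_1$ and $z_2$ have intersection number $\mathrm{Im}(\bar z_1z_2)/\mathrm{vol}$. By \eqref{eq:GZ}, the number $Z_1\cdot\mathfrak tZ_2=k\,(\pi_*Z_1\cdot\pi_*Z_2)$ is therefore $\epsilon$ times the integer
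\[
4k\,x^2\bigl(a_\ell(a_\ell-2)-\ell+1\bigr)\,\frac{\Omega\,\hat h(P)}{L'(E,1)}\,\vartheta.
\]
Multiply by $n_\ell$ and compare with Lemmas~\ref{lem:crossing} and~\ref{lem:heightside}. After clearing denominators by a fixed integer, we obtain in $\ZZ/p^n$
\[
-4k\,x^2\,a_\ell\,n_\ell^2\,\frac{\Omega\,\hat h(P)}{L'(E,1)}\,\vartheta=4k\,x^2\,a_\ell\,n_\ell^2\,\psi\langle P,n_\ell P\rangle.
\]
Since $kx^2\neq0$ does not depend on $\ell$, the proposition follows.
\end{proof}

{\small
\begin{thebibliography}{BDGP}

\bibitem[BDGP]{BDGP} K. Barr\'e-Sirieix, G. Diaz, F. Gramain and G. Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. 124 (1996).

\bibitem[BG]{BG} F. Bergunde and L. Gehrmann, \emph{On the order of vanishing of Stickelberger elements of Hilbert modular forms}, Proc. London Math. Soc. 114 (2017).

\bibitem[BD]{BD} M. Bertolini and H. Darmon, \emph{Derived heights and generalized Mazur--Tate regulators}, Duke Math. J. 76 (1994).

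\bibitem[BH]{BH} D. Bullach and M. Honnor, \emph{On the refined `Birch--Swinnerton-Dyer type' conjectures of Mazur and Tate}, arXiv:2511.07203.

\bibitem[BFH]{BFH} D. Bump, S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. 102 (1990).

\bibitem[BKS]{BKS} D. Burns, M. Kurihara and T. Sano, \emph{On derivatives of Kato's Euler system and the Mazur--Tate conjecture}, arXiv:2103.11535.

\bibitem[BMC]{BMC} D. Burns and D. Macias Castillo, \emph{On refined conjectures of Birch and Swinnerton-Dyer type for Hasse--Weil--Artin $L$-series}, arXiv:1909.03959.

\bibitem[BT1]{BT1} A. Burungale and Y. Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.

\bibitem[BT2]{BT2} A. Burungale and Y. Tian, \emph{Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI}, arXiv:2612.09147.

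\bibitem[B\"u]{Bu} K. B\"uy\"ukboduk, \emph{On Nekov\'a\v{r}'s heights, exceptional zeros and a conjecture of Mazur--Tate--Teitelbaum}, Int. Math. Res. Not. (2016).

\bibitem[Co]{Co} R. Coleman, \emph{Division values in local fields}, Invent. Math. 53 (1979); \emph{Local units modulo circular units}, Proc. Amer. Math. Soc. 89 (1983).

\bibitem[dS]{dS} E. de Shalit, \emph{$p$-adic periods and modular symbols of elliptic curves of prime conductor}, Invent. Math. 121 (1995).

\bibitem[Di]{Di} D. Disegni, \emph{On the $p$-adic Birch and Swinnerton-Dyer conjecture for elliptic curves over number fields}, Kyoto J. Math. 60 (2020); arXiv:1609.02528.

\bibitem[ES1]{X1} \emph{Higher-rank Euler system arguments without big-image hypotheses}, preprint, arXiv:2612.43967.

\bibitem[ES2]{X2} \emph{Rigidity of Euler systems}, preprint, arXiv:2612.45767.

\bibitem[FW]{FW} B. Ferrero and L. Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. 109 (1979).

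\bibitem[Fl]{Fl} M. Flach, \emph{On the cyclotomic main conjecture for the prime $2$}, J. Reine Angew. Math. 661 (2011).

\bibitem[FK]{FK} T. Fukaya and K. Kato, \emph{A formulation of conjectures on $p$-adic zeta functions in noncommutative Iwasawa theory}, Amer. Math. Soc. Transl. Ser. 2, 219 (2006).

\bibitem[GS]{GS} R. Greenberg and G. Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).

\bibitem[GZ]{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).

\bibitem[Ja]{Ja} H. Jacquet, \emph{Sur un r\'esultat de Waldspurger}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[Ka]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

\bibitem[Kob]{Kob} S. Kobayashi, \emph{An elementary proof of the Mazur--Tate--Teitelbaum conjecture for elliptic curves}, Doc. Math., Extra Volume (2006).

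\bibitem[Kol]{Ko} V. Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[Ll]{Ll} J.-P. Llerena-C\'ordova, \emph{Numerical study of refined conjectures of the BSD type}, arXiv:2412.17703.

\bibitem[MT83]{MT83} B. Mazur and J. Tate, \emph{Canonical height pairings via biextensions}, Arithmetic and Geometry I, Birkh\"auser, 1983.

\bibitem[MT87]{MT87} B. Mazur and J. Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. 54 (1987).

\bibitem[MTT]{MTT} B. Mazur, J. Tate and J. Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. 84 (1986).

\bibitem[Ne]{Ne} J. Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem[OA1]{OA1} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint (2026), github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \emph{Exact Birch--Swinnerton-Dyer formula from low Selmer corank}, preprint (2026), github.com/openai/math.

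\bibitem[Ota]{Ota} K. Ota, \emph{Kato's Euler system and the Mazur--Tate refined conjecture of BSD type}, Amer. J. Math. 140 (2018).

\bibitem[PR]{PR} B. Perrin-Riou, \emph{Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques}, Invent. Math. 89 (1987).

\bibitem[Se]{Se} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[Ve]{Ve} R. Venerucci, \emph{Exceptional zero formulae and a conjecture of Perrin-Riou}, Invent. Math. 203 (2016).

\end{thebibliography}
}

\end{document}
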